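\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\id}{\mathbf 1}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dz}{\,\mathrm dz}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title{Gurson's criterion as a bound for all isotropic porous solids:\\ least concave dissipation potentials}
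\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Gurson's yield criterion
\[
 \Bigl(\frac{\Sigma_\eq}{\sigma_0}\Bigr)^2+2f\cosh\Bigl(\frac{3\Sigma_m}{2\sigma_0}\Bigr)\le 1+f^2
\]
for a von Mises solid with porosity $f$ was derived from a single hollow sphere. It has been conjectured that its hydrostatic point, and the viscoplastic analogue of that point, bound the strength of every isotropic porous solid. We prove this conjecture without any assumption on the pores. We also show that the whole Gurson surface is an outer bound whenever the material is isotropic or cubic. The proof reduces the admissible dissipation potentials to the ``least'' concave ones, $\min\{s^2,t^2\}$, and treats each of these by an obstacle problem. For isotropic materials we obtain a bound which improves on both Gurson's criterion and the variational bound of Ponte Casta\~neda. Without symmetry, we show that
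\[
 f\le\Bigl(1-\frac{\Sigma_\eq}{\sigma_0}\Bigr)\exp\Bigl(-\frac{(\frac32|\Sigma_m|-\Sigma_\eq)_+}{\sigma_0}\Bigr)
\]
is the best possible criterion in terms of $\Sigma_m$, $\Sigma_\eq$ and $f$.
\end{abstract}

\tableofcontents

\section{Introduction}

A long-standing problem in the theory of composites is to determine which stresses a porous solid can carry if only the law of the solid phase (the \emph{matrix}) and the volume fraction $f$ of the pores are known. For a linear matrix, the bounds of Hashin and Shtrikman \cite{HS} show that no arrangement of pores resists a hydrostatic load better than Hashin's space-filling assemblage of hollow spheres \cite{Hashin}. For a plastic or creeping matrix, the corresponding statement has, to our knowledge, remained unproved.

The standard model for a perfectly plastic matrix with yield stress $\sigma_0$ is Gurson's criterion \cite{Gurson}
\begin{equation}\label{eq:gurson3}
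 \Bigl(\frac{\Sigma_\eq}{\sigma_0}\Bigr)^2+2f\cosh\Bigl(\frac{3\Sigma_m}{2\sigma_0}\Bigr)\le 1+f^2,
\end{equation}
where $\Sigma_m$ is the mean stress and $\Sigma_\eq$ the von Mises stress. Much of the theory of ductile fracture rests on it \cite{BL}. It is known to be an outer bound for a hollow sphere and for assemblages of such spheres, see Leblond, Perrin and Suquet \cite{LPS}, who also extended it to viscoplasticity. Whether it says anything rigorous about other geometries is a question with several versions.
\begin{description}
\item[Gurson I:] Does every isotropic porous von Mises solid satisfy $|\Sigma_m|\le\frac23\sigma_0\log\frac1f$?
\item[Gurson II:] Does the hollow sphere also give an upper bound for the hydrostatic flow stress if the matrix obeys a power law?
\item[Gurson III:] Does every isotropic porous von Mises solid satisfy \eqref{eq:gurson3} for all loads?
\item[Gurson IV:] What is the best criterion in $(\Sigma_m,\Sigma_\eq,f)$ that holds for all microstructures?
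\end{description}
A positive answer to Gurson I and II is the conjecture discussed by Idiart \cite{Idiart}, who supported it by finding sequential laminates with exactly the hydrostatic response of the hollow sphere. The best explicit bound known to us for all isotropic microstructures is the variational bound \cite{PC91,Willis,Suquet}. It gives only
\[
 |\Sigma_m|\le\frac23\,\sigma_0\,\frac{1-f}{\sqrt f}\,,
\]
which exceeds the conjectured value by an unbounded factor as $f\to0$. The John--Nirenberg inequality yields the order $\log\frac1f$, but not the constant. The sharper bounds in \cite{Bilger,PC12} concern special classes of microstructures.

We answer Gurson I, II and III in the affirmative (Corollaries \ref{cor:hydro} and \ref{cor:gurson}) and solve Gurson IV (Corollary \ref{cor:all} and Proposition \ref{prop:sharp}). Theorem \ref{thm:iso} gives a bound for isotropic materials which contains both \eqref{eq:gurson3} and the variational bound and improves on each of them.

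Our strategy comes from the work of Voss, Martin, Ghiba and Neff \cite{VMGN} on Morrey's conjecture. They describe a class of energies by differential inequalities and reduce a question about the whole class to its ``least'' convex members, for which these inequalities become equations. Their main candidate turns out to be constant on certain radial deformations and on packings of them. We carry out such a reduction for dissipation potentials, and the radial packings become Hashin's assemblages.

To handle the least concave potentials we use partial balayage \cite{GS}. An obstacle problem was combined with an $L^2$ estimate in a similar way by Ouyang, Spector and Stockdale \cite{OSS} to prove a weak-type bound for Riesz transforms, and a related truncation underlies the recent proof of Iwaniec's conjecture \cite{Agazzi}. In the plane, our basic inequality \eqref{eq:basic} follows from \cite{Guerra,Agazzi}, see Section \ref{sec:burkholder}. The proofs below do not rely on these works and hold in every dimension.

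\subsection{Basic definitions}

Let $n\ge2$ and $Y=(0,1)^n$. We write $\Sym(n)$ for the symmetric matrices, $\Sym_0(n)$ for the trace-free ones, $\|\cdot\|$ for the Frobenius norm and $\chi_P$ for the indicator function of $P$. For a stress $\sigma$ and a strain rate $e$ in $\Sym(n)$ we set
\[
 p(\sigma)=\frac{\tr\sigma}{n}\,,\qquad \tau(\sigma)=\sqrt{\frac{n-1}{n}}\,\|\dev\sigma\|\,,\qquad \gamma(e)=\sqrt{\frac{n}{n-1}}\,\|\dev e\|\,.
\]
Then $\langle\sigma,e\rangle\le\tau(\sigma)\gamma(e)$ whenever $\tr e=0$. For $n=3$ we have $p(\Sigma)=\Sigma_m$ and $\tau(\Sigma)=\frac23\Sigma_\eq$.

\begin{definition}
A \emph{dissipation potential} is a continuous non-decreasing function $\varphi\colon[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$. Its \emph{stress potential} is
\[
 \psi(y)=\sup_{s\ge0}\,\bigl(ys-\varphi(s)\bigr)\in[0,\infty]\,,\qquad y\ge0\,.
\]
\end{definition}

\begin{definition}
A \emph{microstructure} with porosity $f\in(0,1)$ is a sequence of measurable sets $P_j\subset Y$ with $\chi_{P_j}\overset{*}{\rightharpoonup}f$ in $L^\infty(Y)$. A sequence $\sigma_j\in L^2(Y;\Sym(n))$ is \emph{admissible} for $\Sigma\in\Sym(n)$ if
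\[
 \Div\sigma_j=0\ \text{ in }\mathcal D'(Y)\,,\qquad \sigma_j=0\ \text{ a.e.\ in }P_j\,,\qquad \sigma_j\rightharpoonup\Sigma\ \text{ in }L^2\,.
\]
The \emph{effective stress potential} is
\[
 \Psi(\Sigma)=\inf\Bigl\{\limsup_{j\to\infty}\int_Y\psi(\tau(\sigma_j))\dx\ \Big|\ (\sigma_j)\text{ admissible for }\Sigma\Bigr\},\qquad\inf\emptyset=\infty\,.
\]
\end{definition}

Lower bounds for $\Psi$ are upper bounds for the strength. A periodic equilibrium field $\sigma$ which vanishes in the pores gives the admissible sequence $\sigma(jx)$. The same is true for almost every realization of a stationary field in an ergodic medium. Hence a lower bound for $\Psi(\Sigma)$ is also one for the usual periodic or stochastic cell formula.

From now on, $p=p(\Sigma)$ and $\tau=\tau(\Sigma)$ denote the invariants of the macroscopic stress.

\section{Square-concave dissipation potentials}

We consider the class
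\[
 \mathfrak D:=\{\varphi\text{ dissipation potential}\mid x\mapsto\varphi(\sqrt x)\text{ is concave}\}\,.
\]
This is the usual hypothesis of the variational method \cite{PC91}. It covers the following matrix laws.
\begin{itemize}
\item \emph{Perfect plasticity:} $\varphi(s)=ks$ with $k>0$. Here $\psi=0$ on $[0,k]$ and $\psi=\infty$ elsewhere, and $K:=\{\Psi=0\}$ is the \emph{strength domain}. For $n=3$, the von Mises condition corresponds to $k=\frac23\sigma_0$.
\item \emph{Power-law creep} with exponent $N\ge1$: $\varphi(s)=\frac N{N+1}s^{1+1/N}$ and $\psi(y)=\frac1{N+1}y^{N+1}$.
\item Positive combinations of these dissipation potentials, such as Bingham's law.
\end{itemize}

\subsection{The hollow sphere}

In a hollow sphere, the incompressible radial velocity with dilatation rate $\theta$ has shear rate $\theta/z$, where $z=\|x\|^n\in(f,1)$. Adding a uniform shear rate $a$ and averaging the squared shear rate over spheres leads to Gurson's integral
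\[
 \int_f^1\varphi\Bigl(\sqrt{a^2+\theta^2/z^2}\Bigr)\dz\,.
\]
For the reader's convenience we recall how it produces \eqref{eq:gurson3}.

\begin{lemma}[\cite{Gurson,LPS}]\label{lem:gurson}
Suppose that $|p|\theta+\tau a\le k\int_f^1\sqrt{a^2+\theta^2/z^2}\dz$ for all $\theta,a\ge0$. Then
\begin{equation}\label{eq:gurson}
 (\tau/k)^2+2f\cosh(p/k)\le1+f^2\,.
\end{equation}
Every point with $\tau>0$ and equality in \eqref{eq:gurson} gives equality in the hypothesis for $a=1$ and some $\theta\ge0$.
\end{lemma}
\begin{proof}
For $a=1$, the right-hand side of the hypothesis equals $\theta p_\theta+\tau_\theta$ with
\[
 p_\theta=k\Bigl(\arsinh\frac\theta f-\arsinh\theta\Bigr),\qquad \tau_\theta=k\Bigl(\sqrt{1+\theta^2}-\sqrt{f^2+\theta^2}\Bigr).
\]
Since $f\cosh(p_\theta/k)=\sqrt{f^2+\theta^2}\sqrt{1+\theta^2}-\theta^2$, the point $(p_\theta,\tau_\theta)$ satisfies \eqref{eq:gurson} with equality. As $\theta$ runs through $[0,\infty)$, $p_\theta$ runs through $[0,k\log\frac1f)$. This proves the last claim.

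The choice $a=0$ shows that $|p|\le k\log\frac1f$. If $|p|=p_\theta$ for some $\theta$, then $\tau\le\tau_\theta$. If $|p|=k\log\frac1f$, then $\tau\le\tau_\theta$ for all $\theta$, so $\tau=0$. In both cases \eqref{eq:gurson} follows.
\end{proof}

\subsection{The variational bound}

Comparison with a linear material gives, for isotropic microstructures \cite{PC91,Willis,Suquet},
\begin{equation}\label{eq:variational}
 \Psi(\Sigma)\ge(1-f)\,\psi\Bigl(\frac{M}{1-f}\Bigr),\qquad M^2=fp^2+\Bigl(1+\frac{2f}{n}\Bigr)\tau^2\,.
\end{equation}
For perfect plasticity this is the ellipse $M\le(1-f)k$. It is better than \eqref{eq:gurson} in pure shear and worse under hydrostatic load. We will recover \eqref{eq:variational} in Section \ref{sec:comparison}.

\section{Least concave candidates}

\subsection{The reduction}

For smooth $\varphi$, membership in $\mathfrak D$ amounts to the two inequalities
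\[
 \varphi'(s)\ge0\qquad\text{and}\qquad s\,\varphi''(s)\le\varphi'(s)\,.
\]
In the spirit of \cite{VMGN}, we look for potentials which turn one of them into an equation at almost every point. The first equation is solved by constants and the second by multiples of $s^2$. Joining the two solutions gives the \emph{least concave candidates}
\[
 \boxed{\ \varphi_t(s):=\min\{s^2,t^2\}\,,\qquad t>0\,.\ }
\]
These functions are not convex and describe no material. Nevertheless, they generate the whole class, as is familiar from the theory of majorization \cite{HLP}.

\begin{lemma}\label{lem:reduction}
For each $\varphi\in\mathfrak D$ there are $c\ge0$ and a measure $\nu\ge0$ on $(0,\infty)$ with
\[
 \varphi(s)=c\,s^2+\int_{(0,\infty)}\varphi_t(s)\,\mathrm d\nu(t)\qquad\text{for all }s\ge0\,.
\]
\end{lemma}
\begin{proof}
The right derivative of $x\mapsto\varphi(\sqrt x)$ is non-negative, non-increasing and right-continuous on $(0,\infty)$. It therefore has the form $c+\nu((\sqrt x,\infty))$. Integrate from $0$ to $s^2$ and apply Tonelli's theorem.
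\end{proof}

\subsection{Enlarging the pores}

In the rest of this section, $P\subset Y$ is a fixed measurable set with $|P|=f\in(0,1)$. Let $u\in H^2_\per(Y)$ be the solution with mean zero of
\begin{equation}\label{eq:newton}
 \Delta u=\frac{\chi_P}{f}-1\,.
\end{equation}
The strain rate $\frac1n\id+\nabla^2u$ is trace-free outside $P$, and it will play the role of the radial field. In a hollow sphere, the field outside a concentric ball does not change if we spread the source over that ball. The next lemma provides a substitute for these balls.

\begin{lemma}\label{lem:balayage}
For every $m\in[f,1)$ there is a measurable set $S_m$ with $P\subset S_m\subset Y$ and $|S_m|=m$ such that
\begin{equation}\label{eq:outside}
 \int_{Y\setminus S_m}\gamma(\theta\,\nabla^2u+D)^2\dx\le\theta^2\Bigl(\frac1m-1\Bigr)+\gamma(D)^2
\end{equation}
for all $\theta\in\R$ and $D\in\Sym_0(n)$.
\end{lemma}
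\begin{proof}
We first construct $S_m$ and a function $w\in H^2_\per(Y)$ such that
\begin{equation}\label{eq:swept}
 \Delta(u+w)=\frac{\chi_{S_m}}{m}-1\qquad\text{and}\qquad\nabla^2w=0\ \text{ a.e.\ in }Y\setminus S_m\,.
\end{equation}
For $m=f$ take $S_m=P$ and $w=0$. For $m>f$ let $h=\frac1m-\frac{\chi_P}f$ and minimize
\[
 \int_Y\tfrac12\|\nabla w\|^2+h\,w\dx\qquad\text{over}\quad w\in H^1_\per(Y)\,,\ w\ge0\,.
\]
Since $\int_Yh\dx=\frac1m-1>0$, Poincar\'e's inequality shows that this convex functional is coercive on the admissible set. Let $w$ be a minimizer and $S=\{w>0\}$.

Let $\zeta\ge0$ be smooth and periodic. The variations $w+\varepsilon\zeta$ show that $\Delta w\le h$ in the sense of distributions. Next, put $\beta_\delta=\min\{w/\delta,1\}$ for $\delta>0$. Then $w-\varepsilon\beta_\delta\zeta\ge0$ for small $\varepsilon>0$. As $\langle\nabla w,\nabla\beta_\delta\rangle\ge0$, we get
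\[
 0\ge\int_Y\langle\nabla w,\nabla(\beta_\delta\zeta)\rangle+h\,\beta_\delta\zeta\dx\ge\int_Y\beta_\delta\bigl(\langle\nabla w,\nabla\zeta\rangle+h\,\zeta\bigr)\dx\,.
\]
We let $\delta\to0$ and use that $\nabla w=0$ a.e.\ outside $S$. This gives $\Delta w\ge h\chi_S$, and altogether
\[
 h\chi_S\le\Delta w\le h\,.
\]
Thus $\Delta w$ is bounded, $w\in H^2_\per(Y)$, and $\Delta w=h$ a.e.\ in $S$. Almost everywhere outside $S$ we have $\nabla w=0$, hence $\nabla^2w=0$, hence $h\ge0$. Since $h<0$ on $P$, the set $S$ contains $P$ up to a null set. Therefore \eqref{eq:swept} holds with $S_m=S\cup P$, and integrating it over $Y$ gives $|S_m|=m$.

For $U\in H^2_\per(Y)$, Parseval's identity gives $\int_Y\|\nabla^2U\|^2\dx=\int_Y(\Delta U)^2\dx$, and so $\int_Y\gamma(\nabla^2U)^2\dx=\int_Y(\Delta U)^2\dx$. Moreover, $\nabla^2U$ has mean zero. With $U=u+w$, the left-hand side of \eqref{eq:outside} is at most
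\[
 \int_Y\gamma(\theta\,\nabla^2U+D)^2\dx=\theta^2\int_Y\Bigl(\frac{\chi_{S_m}}m-1\Bigr)^2\dx+\gamma(D)^2=\theta^2\Bigl(\frac1m-1\Bigr)+\gamma(D)^2\,.\qedhere
\]
\end{proof}

\subsection{The comparison profile}

For $\theta,b\ge0$ and $z\in[f,1]$ we define
\begin{equation}\label{eq:profile}
 g_{\theta,b}(z):=\begin{cases}\max\{\theta/z,\ \theta+b\}&\text{if }\theta+b\le\theta/f\,,\\[2pt] \sqrt{\theta^2/f+b^2/(1-f)}&\text{if }\theta+b>\theta/f\,,\end{cases}
\end{equation}
and, for $a\in\R$,
\[
 \boxed{\ \Phi_f(\theta,a,b):=\int_f^1\varphi\Bigl(\sqrt{a^2+g_{\theta,b}(z)^2}\Bigr)\dz\,.\ }
\]
The two expressions in \eqref{eq:profile} agree when $\theta+b=\theta/f$, so $\Phi_f(\theta,a,b)$ is continuous in $(f,\theta,a,b)$. We have $g_{\theta,b}(z)\ge g_{\theta,0}(z)=\theta/z$, and $\Phi_f(\theta,a,0)$ is Gurson's integral. Direct integration gives
\begin{equation}\label{eq:tail}
 \int_m^1g_{\theta,b}^2\dz=\theta^2\Bigl(\frac1m-1\Bigr)+b^2
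\end{equation}
for $m=f$ and, if $\theta+b<\theta/f$, for all $m\in[f,\frac\theta{\theta+b}]$.

\begin{proposition}\label{prop:comparison}
Let $\theta,b\ge0$, and let $H\colon Y\setminus P\to[0,\infty)$ be measurable with
\begin{equation}\label{eq:controlled}
 \int_{Y\setminus S_m}H\dx\le\theta^2\Bigl(\frac1m-1\Bigr)+b^2\qquad\text{for all }m\in[f,1)\,.
\end{equation}
Then $\int_{Y\setminus P}\varphi\bigl(\sqrt{a^2+H}\bigr)\dx\le\Phi_f(\theta,a,b)$ for all $\varphi\in\mathfrak D$ and $a\in\R$.
\end{proposition}
\begin{proof}
The function $s\mapsto\varphi(\sqrt{a^2+s^2})-\varphi(|a|)$ belongs to $\mathfrak D$, and $|Y\setminus P|=1-f$. We may therefore assume $a=0$. By Lemma \ref{lem:reduction}, and since $s^2=\sup_t\varphi_t(s)$, it suffices to consider the least concave candidates. Writing $g=g_{\theta,b}$, we have to show that
\begin{equation}\label{eq:least}
 \int_{Y\setminus P}\min\{H,t^2\}\dx\le\int_f^1\min\{g^2,t^2\}\dz\qquad\text{for all }t>0\,.
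\end{equation}
The profile $g$ is non-increasing. If $t\le g(1)$, the right-hand side equals $(1-f)t^2$ and there is nothing to prove. Let $t>g(1)$. If $t\ge g(f)$, set $m=f$. Otherwise $g$ is not constant, so $\theta+b<t<\theta/f$, and we set $m=\theta/t\in(f,\frac\theta{\theta+b})$. In both cases, \eqref{eq:tail} shows that the right-hand side of \eqref{eq:least} equals
\[
 t^2(m-f)+\theta^2\Bigl(\frac1m-1\Bigr)+b^2\,.
\]
On the left-hand side we estimate the integrand by $t^2$ on $S_m\setminus P$, which has measure $m-f$, and by $H$ on $Y\setminus S_m$. Now \eqref{eq:least} follows from \eqref{eq:controlled}.
\end{proof}

In particular, for every pore set and every $\varphi\in\mathfrak D$,
\begin{equation}\label{eq:basic}
 \int_{Y\setminus P}\varphi\bigl(\gamma(\nabla^2u)\bigr)\dx\le\int_f^1\varphi\Bigl(\frac1z\Bigr)\dz\,.
\end{equation}

\section{Microstructures without symmetry}

From now on, $\varphi\in\mathfrak D$ and $(P_j)$ is a microstructure with porosity $f$. We pass from strain rates to stresses by the principle of virtual power.

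\begin{lemma}\label{lem:power}
Let $E\in\Sym(n)$, and let $v_j\in H^1(Y;\R^n)$ converge to $0$ in $L^2$. Suppose that $e_j=E+\sym\nabla v_j$ is trace-free a.e.\ in $Y\setminus P_j$. Then, for all $\Sigma\in\Sym(n)$,
\[
 \langle\Sigma,E\rangle\le\Psi(\Sigma)+\liminf_{j\to\infty}\int_{Y\setminus P_j}\varphi(\gamma(e_j))\dx\,.
\]
\end{lemma}
\begin{proof}
Let $(\sigma_j)$ be admissible for $\Sigma$, and let $\eta\in C_0^\infty(Y)$ with $0\le\eta\le1$. Since $\Div\sigma_j=0$,
\[
 \int_Y\eta\,\langle\sigma_j,e_j\rangle\dx=\int_Y\eta\,\langle\sigma_j,E\rangle-\langle\sigma_j,v_j\otimes\nabla\eta\rangle\dx\ \longrightarrow\ \langle\Sigma,E\rangle\int_Y\eta\dx\,.
\]
In $P_j$ we have $\langle\sigma_j,e_j\rangle=0$. Outside $P_j$ we have $\langle\sigma_j,e_j\rangle\le\psi(\tau(\sigma_j))+\varphi(\gamma(e_j))$, and both terms are non-negative. Hence
\[
 \langle\Sigma,E\rangle\int_Y\eta\dx\le\limsup_{j\to\infty}\int_Y\psi(\tau(\sigma_j))\dx+\liminf_{j\to\infty}\int_{Y\setminus P_j}\varphi(\gamma(e_j))\dx\,.
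\]
Let $\eta\nearrow1$ and take the infimum over $(\sigma_j)$.
\end{proof}

Put $f_j=|P_j|$, so that $f_j\to f$, and let $u_j$ solve \eqref{eq:newton} for $P_j$ and $f_j$. Then $\Delta u_j\rightharpoonup0$ in $L^2$, and therefore $\nabla u_j\to0$ in $L^2$. For $\theta\ge0$ and $D\in\Sym_0(n)$, the strain rates
\begin{equation}\label{eq:test}
 e_j(D):=\pm\theta\Bigl(\frac1n\id+\nabla^2u_j\Bigr)+D
\end{equation}
thus satisfy the hypotheses of Lemma \ref{lem:power} with $E=\pm\frac\theta n\id+D$. We always choose the sign so that $\pm p=|p|$. We call $D$ \emph{aligned} with $\Sigma$ if $\langle\Sigma,D\rangle=\tau\,\gamma(D)$. Aligned matrices exist for each prescribed value of $\gamma(D)$.

\begin{theorem}\label{thm:all}
For every microstructure, every $\Sigma\in\Sym(n)$ and all $\theta,b\ge0$,
\[
 \Psi(\Sigma)\ge|p|\,\theta+\tau\,b-\Phi_f(\theta,0,b)\,.
\]
\end{theorem}
\begin{proof}
Let $D$ be aligned with $\Sigma$ and $\gamma(D)=b$. By Lemma \ref{lem:balayage}, the function $H=\gamma(e_j(D))^2$ satisfies \eqref{eq:controlled} for the set $P_j$. Proposition \ref{prop:comparison} gives
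\[
 \int_{Y\setminus P_j}\varphi(\gamma(e_j(D)))\dx\le\Phi_{f_j}(\theta,0,b)\,,
\]
and Lemma \ref{lem:power} completes the proof.
\end{proof}

The case $b=0$ settles Gurson I and II. No isotropy is needed.

\begin{corollary}\label{cor:hydro}
Every microstructure satisfies
\begin{equation}\label{eq:hydro}
 \Psi(\Sigma)\ge\sup_{\theta\ge0}\Bigl(|p|\,\theta-\int_f^1\varphi(\theta/z)\dz\Bigr).
\end{equation}
For perfect plasticity, this means that $|p|\le k\log\frac1f$ on $K$. For power-law creep it reads
\[
 \Psi(\Sigma)\ge\frac{|p|^{N+1}}{N+1}\,\bigl[N\,(f^{-1/N}-1)\bigr]^{-N}.
\]
\end{corollary}

The last expression is the exact potential of the hollow sphere \cite{LPS}.

\begin{corollary}\label{cor:all}
For perfect plasticity, every microstructure and every $\Sigma\in K$,
\begin{equation}\label{eq:all}
 \boxed{\ f\le\Bigl(1-\frac\tau k\Bigr)\exp\Bigl(-\frac{(|p|-\tau)_+}{k}\Bigr).\ }
\end{equation}
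\end{corollary}
\begin{proof}
Lemma \ref{lem:power} with $v_j=0$ and an aligned $E\in\Sym_0(n)$ gives the elementary bound $\tau\le(1-f)k$. This is \eqref{eq:all} for $|p|\le\tau$, and it shows that $m:=1-\tau/k\in[f,1]$. For $\theta=m$ and $b=1-m$ we have $g_{\theta,b}(z)=\max\{m/z,1\}$, so Theorem \ref{thm:all} yields
\[
 m\,|p|+(1-m)\,\tau\le k\,m\log\frac mf+k\,(1-m)\,.
\]
Since $k(1-m)=\tau$, this reduces to $|p|-\tau\le k\log\frac mf$.
\end{proof}

\section{Isotropic microstructures}

For an orthogonal matrix $Q$ we write $\Sigma_Q=Q\Sigma Q^T$ and $D_Q=QDQ^T$. A material has the symmetry group $G$ if $\Psi(\Sigma_Q)=\Psi(\Sigma)$ for all $Q\in G$. We state our bounds for $\sup_{Q\in G}\Psi(\Sigma_Q)$. In this form they hold for every microstructure, and in the presence of symmetry they bound $\Psi(\Sigma)$ itself.

\subsection{Obtaining Gurson's criterion}

Let $G$ be a closed group of orthogonal matrices which acts irreducibly on $\R^n$. Examples are $\SO(n)$ and the symmetry group of the cube. For $D\in\Sym_0(n)$, the mean of $D_Q$ with respect to Haar measure is symmetric, trace-free and commutes with $G$. Its eigenspaces are invariant, so it vanishes. By Carath\'eodory's theorem, there is an average $\E$ over finitely many $Q\in G$ such that
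\begin{equation}\label{eq:first}
 \E\,D_Q=0\,.
\end{equation}

\begin{theorem}\label{thm:gurson}
If $G$ acts irreducibly on $\R^n$, then for all $\Sigma\in\Sym(n)$ and $\theta,a\ge0$,
\[
 \sup_{Q\in G}\Psi(\Sigma_Q)\ge|p|\,\theta+\tau\,a-\int_f^1\varphi\Bigl(\sqrt{a^2+\theta^2/z^2}\Bigr)\dz\,.
\]
\end{theorem}
\begin{proof}
Let $D$ be aligned with $\Sigma$ and $\gamma(D)=a$. We apply Lemma \ref{lem:power} to $\Sigma_Q$ and $e_j(D_Q)$ and average over $Q$:
\begin{equation}\label{eq:averaged}
 |p|\,\theta+\tau\,\gamma(D)\le\sup_{Q\in G}\Psi(\Sigma_Q)+\liminf_{j\to\infty}\int_{Y\setminus P_j}\E\,\varphi\bigl(\gamma(e_j(D_Q))\bigr)\dx\,.
\end{equation}
By \eqref{eq:first}, the mixed term drops out of the mean square, so that
\[
 \E\,\gamma(e_j(D_Q))^2=a^2+H_j\,,\qquad H_j:=\theta^2\gamma(\nabla^2u_j)^2\,.
\]
By Jensen's inequality for $x\mapsto\varphi(\sqrt x)$, the integrand in \eqref{eq:averaged} is at most $\varphi(\sqrt{a^2+H_j})$. Lemma \ref{lem:balayage} shows that $H_j$ satisfies \eqref{eq:controlled} with $b=0$. By Proposition \ref{prop:comparison}, the integral is at most $\Phi_{f_j}(\theta,a,0)$, which converges to $\Phi_f(\theta,a,0)$.
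\end{proof}

Together with Lemma \ref{lem:gurson}, this settles Gurson III.

\begin{corollary}\label{cor:gurson}
Let the matrix be perfectly plastic and let $K$ be invariant under a closed group of orthogonal matrices acting irreducibly on $\R^n$. Then every $\Sigma\in K$ satisfies Gurson's criterion \eqref{eq:gurson}, which is \eqref{eq:gurson3} for $n=3$. In particular, this holds for all isotropic and all cubic materials.
\end{corollary}

\subsection{Obtaining a stronger bound}

For $G=\SO(n)$ we can do better by adding the shear field of Hashin and Shtrikman \cite{HS} to \eqref{eq:test}. Let
\[
 \kappa:=\sqrt{\frac{2f}{n(1-f)}}\,.
\]

\begin{theorem}\label{thm:iso}
For all $\Sigma\in\Sym(n)$ and $\theta,a,b\ge0$,
\[
 \boxed{\ \sup_{Q\in\SO(n)}\Psi(\Sigma_Q)\ge|p|\,\theta+\tau\,(a+\kappa b)-\Phi_f(\theta,a,b)\,.\ }
\]
\end{theorem}
\begin{proof}
By Theorem \ref{thm:gurson} we may assume $b>0$. Let $D$ be aligned with $\Sigma$ and $\gamma(D)=a+\kappa b$. The group $\SO(n)$ acts irreducibly on $\Sym_0(n)$, which has dimension $d=\frac12(n-1)(n+2)$. The Haar mean of $D_Q\otimes D_Q$ is therefore $\|D\|^2/d$ times the identity on $\Sym_0(n)$. By Carath\'eodory's theorem, we can choose the finite average $\E$ so that it has this second moment and satisfies \eqref{eq:first}.

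For $\xi\in\mathbb Z^n\setminus\{0\}$, let $\Gamma(\xi)$ be the orthogonal projection of $\Sym_0(n)$ onto the $(n-1)$-dimensional space $\{\sym(y\otimes\xi)\mid y\perp\xi\}$. Then
\begin{equation}\label{eq:alpha}
 \E\,\langle\Gamma(\xi)D_Q,D_Q\rangle=\E\,\|\Gamma(\xi)D_Q\|^2=\alpha\,\|D\|^2\,,\qquad\alpha:=\frac{n-1}d=\frac2{n+2}\,.
\end{equation}
Let $\rho_j=\chi_{P_j}-f_j$ and
\[
 Z_{j,Q}(x):=\sum_{\xi\ne0}\widehat\rho_j(\xi)\,\Gamma(\xi)D_Q\,e^{2\pi i\langle\xi,x\rangle}\,.
\]
By the definition of $\Gamma$, this is the symmetric gradient of a divergence-free field in $H^1_\per(Y;\R^n)$ with mean zero, which depends linearly and boundedly on $\rho_j\in L^2$. Since $\rho_j\rightharpoonup0$, these fields converge to $0$ in $L^2$. Hence Lemma \ref{lem:power} applies to
\[
 \widetilde e_{j,Q}:=e_j(D_Q)+\omega\,Z_{j,Q}\,,\qquad\omega:=\frac{\kappa\,b}{\alpha f\,\gamma(D)}\,,
\]
and \eqref{eq:averaged} holds with $\widetilde e_{j,Q}$ in place of $e_j(D_Q)$.

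Write $Z_{j,Q}=\alpha\rho_jD_Q+R_{j,Q}$. By \eqref{eq:first} and \eqref{eq:alpha}, comparison of Fourier coefficients gives
\[
 \E\,R_{j,Q}=0\qquad\text{and}\qquad\E\,\langle R_{j,Q},D_Q\rangle=0\qquad\text{a.e.\ in }Y\,.
\]
Since $\int_Y\rho_j^2\dx=f_j(1-f_j)$, Parseval's identity and \eqref{eq:alpha} then give
\[
 \int_Y\E\,\gamma(R_{j,Q})^2\dx=\alpha(1-\alpha)\,f_j(1-f_j)\,\gamma(D)^2\,.
\]
Outside $P_j$ we have $\rho_j=-f_j$. There, all mixed terms vanish in the mean, and
\[
 \E\,\gamma(\widetilde e_{j,Q})^2=a_j^2+H_j\,,\qquad a_j:=(1-\alpha\omega f_j)\,\gamma(D)\,,\qquad H_j:=\theta^2\gamma(\nabla^2u_j)^2+\omega^2\,\E\,\gamma(R_{j,Q})^2\,.
\]
By Lemma \ref{lem:balayage}, $H_j$ satisfies \eqref{eq:controlled} with $b$ replaced by
\[
 b_j:=\omega\,\gamma(D)\sqrt{\alpha(1-\alpha)f_j(1-f_j)}\,.
\]
Jensen's inequality and Proposition \ref{prop:comparison} now bound the integral in \eqref{eq:averaged} by $\Phi_{f_j}(\theta,a_j,b_j)$. Finally, $a_j\to a$, and $b_j\to b$ because $\frac{1-\alpha}\alpha=\frac n2$.
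\end{proof}

\begin{remark}
For a given $\Sigma$, both proofs use only finitely many rotations. The two theorems therefore apply to the homogenized potential of an ergodic random medium, where admissible sequences exist only for almost every realization.
\end{remark}

\subsection{Comparison}\label{sec:comparison}

\begin{proposition}\label{prop:strict}
For isotropic $\Psi$, Theorem \ref{thm:iso} implies the variational bound \eqref{eq:variational}. For perfect plasticity, it excludes from $K$
\begin{itemize}
\item[i)] every point of the ellipse $M=(1-f)k$ with $|p|>\kappa\tau$,
\item[ii)] every point of Gurson's surface with $\tau>0$.
\end{itemize}
\end{proposition}
\begin{proof}
By Jensen's inequality and \eqref{eq:tail},
\begin{equation}\label{eq:jensen}
 \Phi_f(\theta,a,b)\le(1-f)\,\varphi\Bigl(\sqrt{a^2+\theta^2/f+b^2/(1-f)}\Bigr).
\end{equation}
For $(\theta,a,b)=\lambda\,(f|p|,\ \tau,\ (1-f)\kappa\tau)$, Theorem \ref{thm:iso} thus gives $\Psi(\Sigma)\ge\lambda M^2-(1-f)\varphi(\lambda M)$. The supremum over $\lambda>0$ is \eqref{eq:variational}.

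Now let $\varphi(s)=ks$. If $|p|>\kappa\tau$, the above parameters satisfy $\theta+b<\theta/f$. Then $g_{\theta,b}$ is not constant and \eqref{eq:jensen} is strict, which proves i).

For ii), Lemma \ref{lem:gurson} provides $\theta\ge0$ with $|p|\theta+\tau=\Phi_f(\theta,1,0)$. From $g_{\theta,b}\ge g_{\theta,0}$ and \eqref{eq:tail} we get $\Phi_f(\theta,1,b)\le\Phi_f(\theta,1,0)+\frac k2b^2$. Hence the lower bound in Theorem \ref{thm:iso} is at least $\kappa\tau b-\frac k2b^2$, which is positive for small $b>0$.
\end{proof}

Table \ref{tab} lists the bounds for the two basic loads. For $f=10^{-3}$, for example, the bound on $|p|/k$ drops from $31.6$ to the optimal value $6.91$.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|l|c|c}
Bound & Materials & $|p|/k$ at $\tau=0$ & $\tau/k$ at $p=0$\\\hline
variational bound \eqref{eq:variational} & isotropic & $(1-f)/\sqrt f$ & $(1-f)/\sqrt{1+2f/n}$\\
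Corollary \ref{cor:all} & all & $\log(1/f)$ & $1-f$\\
Corollary \ref{cor:gurson} & isotropic or cubic & $\log(1/f)$ & $1-f$\\
Theorem \ref{thm:iso} & isotropic & $\log(1/f)$ & $(1-f)/\sqrt{1+2f/n}$
\end{tabular}
\caption{Upper bounds for the strength of a perfectly plastic porous solid.}\label{tab}
\end{table}

\section{Connection to the Burkholder functional}\label{sec:burkholder}

The extremal energy of \cite{VMGN} is related to Burkholder's functional, and it was proved to be quasiconvex in \cite{AFGKK}. Our candidates belong to the same circle of ideas. Let $n=2$, write a real-linear map as $Az=a_+z+a_-\bar z$, and consider the function of Burkholder and \v Sver\'ak
\[
 L(A)=\begin{cases}|a_+|^2-|a_-|^2&\text{if }|a_+|+|a_-|\le1\,,\\ 2|a_+|-1&\text{otherwise.}\end{cases}
\]
It is quasiconvex by \cite[Theorem 1]{Agazzi}, and the case of Hessians had been proved in \cite{Guerra}. These papers deduce the corresponding statements for Burkholder's functionals from that for $L$, much as we deduce the power laws from $\varphi_t$.

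Let $1\le t\le1/f$ and $A=\frac1t(\id+2\nabla^2u)$ with $u$ from \eqref{eq:newton}. Then $a_+=\chi_P/(tf)$ and $|a_-|=\gamma(\nabla^2u)/t$. Therefore
\[
 L(A)=-\frac1{t^2}\,\varphi_t\bigl(\gamma(\nabla^2u)\bigr)\quad\text{outside }P\,,\qquad L(A)=\frac2{tf}-1\quad\text{in }P\,.
\]
The quasiconvexity inequality $\int_YL(A)\dx\ge L(\frac1t\id)=t^{-2}$ becomes
\[
 \int_{Y\setminus P}\varphi_t\bigl(\gamma(\nabla^2u)\bigr)\dx\le2t-ft^2-1=\int_f^1\varphi_t\Bigl(\frac1z\Bigr)\dz\,,
\]
which is \eqref{eq:basic} for $\varphi_t$. We thus claim no novelty for \eqref{eq:basic} in the plane. For $n=2$ and $\varphi(s)=s$, it is a periodic counterpart of the sharp estimate of Eremenko and Hamilton \cite{EH} for the Beurling transform of an indicator function.

\section{Radially symmetric stress fields}

It remains to show that \eqref{eq:hydro} and \eqref{eq:all} cannot be improved. The building block is the classical stress field of the hollow sphere.

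\begin{lemma}\label{lem:radial}
Let $0<f'\le1$, let $T\colon[f',1]\to[0,\infty)$ be continuous, and put $c(z)=\int_{f'}^zT(y)\frac{\mathrm dy}y$. With $z=\|x\|^n$ and $\hat x=x/\|x\|$, define
\[
 \sigma(x)=\begin{cases}0&\text{if }z\le f'\,,\\ c(z)\,\id+\frac n{n-1}\,T(z)\,(\id-\hat x\otimes\hat x)&\text{if }f'<z<1\,,\\ c(1)\,\id&\text{if }z\ge1\,.\end{cases}
\]
Then $\Div\sigma=0$ in $\R^n$, $\tau(\sigma)=T(z)$ in the shell, and $\sigma$ has mean $c(1)\id$ on the unit ball.
\end{lemma}
\begin{proof}
In the shell, the divergences of the two summands are $nT\hat x/\|x\|$ and $-nT\hat x/\|x\|$. The traction $\sigma\hat x$ is continuous across both spheres, so $\Div\sigma=0$. The value of $\tau(\sigma)$ follows from $\|\dev(\hat x\otimes\hat x)\|^2=\frac{n-1}n$. Finally, $\sigma-c(1)\id$ is divergence-free with compact support and therefore has integral zero.
\end{proof}

By Vitali's theorem, an open set $A_j\subset Y$ can be filled, up to a null set, with disjoint balls of diameter at most $1/j$. We place a rescaled copy of $\sigma$ in each ball and put $c(1)\id$ outside $A_j$. The resulting fields are divergence-free and bounded, and they converge weakly to $c(1)\id$. Their pore sets satisfy $\chi_{P_j}-f'\chi_{A_j}\overset*\rightharpoonup0$. We call this an \emph{assemblage} in $A_j$.

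\begin{proposition}\label{prop:sharp}
\begin{itemize}
\item[i)] Let $\varphi\in\mathfrak D$ be convex, $\theta>0$ and $p=\int_f^1\varphi'(\theta/z)\frac{\mathrm dz}z$. Then an assemblage in $Y$ with $f'=f$ gives equality in \eqref{eq:hydro} at $\Sigma=\pm p\,\id$. For power-law creep, this covers all non-zero hydrostatic loads.
\item[ii)] Let $n\ge3$ and let the matrix be perfectly plastic. For every pair $(p,\tau)$ with $\tau\ge0$ satisfying \eqref{eq:all}, there are a microstructure with porosity $f$ and a stress $\Sigma\in K$ with these invariants.
\end{itemize}
\end{proposition}
\begin{proof}
i) The derivative of $\varphi$ cannot jump downwards by convexity, nor upwards because $\varphi\in\mathfrak D$. Thus $\varphi\in C^1(0,\infty)$. For $T(z)=\varphi'(\theta/z)$ we have $c(1)=p$ and $\psi(T(z))=T(z)\,\theta/z-\varphi(\theta/z)$. The assemblage gives
\[
 \Psi(\pm p\,\id)\le\int_f^1\psi(T(z))\dz=p\,\theta-\int_f^1\varphi(\theta/z)\dz\,,
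\]
and the reverse inequality is \eqref{eq:hydro}.

ii) Admissible stress fields can be multiplied by any factor in $[-1,1]$. It is therefore enough to treat the points with $p\ge0$ and equality in \eqref{eq:all}. For $m\in(0,1]$, let $A_j(m)$ be the interior of the set of all $x\in Y$ for which the fractional part of $jx_n$ is less than $m$. Let $\Pi$ be the orthogonal projection onto $\{x_n=0\}$. A matrix field which depends only on $x_n$ and has vanishing last column is divergence-free.

Suppose first that $p\le\tau=(1-f)k$. Since $n\ge3$, there is $B\in\Sym_0(n)$ with vanishing last column and $\frac{n-1}n\|B\|^2=\tau^2-p^2$. Then $\Sigma=\frac n{n-1}\,p\,\Pi+B$ has the invariants $(p,\tau)$. We take $P_j=A_j(f)$ and $\sigma_j=\Sigma/(1-f)$ outside $P_j$. This sequence is admissible and satisfies $\tau(\sigma_j)\le k$.

Otherwise $\tau=(1-m)k$ and $p=\tau+k\log\frac mf$ for some $m\in(f,1]$. We take an assemblage in $A_j(m)$ with $f'=f/m$ and $T\equiv k$, and add the stress $\frac n{n-1}\,k\,\Pi$ outside $A_j(m)$. The porosity is $mf'=f$, and $\tau(\sigma_j)=k$ a.e.\ in the matrix. The weak limit
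\[
 \Sigma=k\log\frac mf\,\id+\frac n{n-1}\,(1-m)\,k\,\Pi
\]
has the invariants $(p,\tau)$.
\end{proof}

\begin{remark}
The point $p=\tau=(1-f)k$ is attained by a laminate and violates \eqref{eq:gurson}. Hence the symmetry assumption in Corollary \ref{cor:gurson} cannot be dropped.
\end{remark}

\section{Summary}

Every square-concave dissipation potential is a superposition of the quadratic one and the least concave candidates $\min\{s^2,t^2\}$. For each candidate, one and the same trial field dissipates no more in an arbitrary porous body than the radial field does in a hollow sphere. Consequently, no microstructure is stronger under hydrostatic load than an assemblage of hollow spheres (Corollary \ref{cor:hydro}).

For perfect plasticity, Gurson's criterion is an outer bound for every isotropic or cubic material (Corollary \ref{cor:gurson}). Without symmetry it has to be replaced by \eqref{eq:all}, which for $n\ge3$ is optimal among criteria depending only on $p$, $\tau$ and $f$ (Proposition \ref{prop:sharp}).

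Two questions remain open. For isotropic materials, Proposition \ref{prop:strict} shows that Gurson's surface can be reached only at its hydrostatic points, but we do not determine the optimal bound for the other loads. For general microstructures, we do not know how the optimal criterion depends on the third invariant of the stress.

\end{document}
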